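\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Dav}{\mathsf{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\diam}{\operatorname{diam}}

\title[Polylogarithmic Degree Bounds]{Polylogarithmic Degree Bounds for Invariants and Their Syzygies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $G$ be a finite group whose elements have order at most $m$.
We prove that in characteristic $0$ every invariant ring of $G$ is generated
in degree at most $(m\log|G|)^{c}$, where $c$ is bounded by a polynomial in
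$\log m$. Up to a factor linear in $i$, the same bound holds for the $i$-th
syzygies. For groups of bounded exponent this replaces $|G|$ by a power of
$\log|G|$ in the bounds of Noether and Derksen, which is best possible apart
from the value of the power. For arbitrary finite groups it follows that
the Noether number is quasi-polynomially equivalent to the largest Noether
number of an abelian subgroup.
\end{abstract}
\maketitle

\section{Introduction}
Let $G$ be a finite group and let $V$ be a finite dimensional complex
representation of $G$. We write $\beta_G(V)$ for the largest degree in a
minimal system of homogeneous generators of $R=\CC[V]^G$. Such a system makes
$R$ a module over a graded polynomial ring, and $\beta^i_G(V)$ is the
largest degree of a generator of the $i$-th term in the minimal free
resolution of this module. Let $\tau_G(V)$ be the least $d$ such that the
ideal $R_+\CC[V]$ contains all forms of degree $d$. The maxima of
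$\beta_G(V)$ and $\tau_G(V)$ over all $V$ are denoted by $\beta(G)$ and
$\tau(G)$. The first of these is the {\it Noether number} of $G$.
Logarithms are taken to base $2$, and $C$ stands for a positive absolute
constant which may change from one occurrence to the next.

The inequality $\beta(G)\leq|G|$ goes back to Noether~\cite{Noether}.
Fleischmann~\cite{Fleischmann} and Fogarty~\cite{Fogarty} extended it to
coprime characteristic, and Fogarty's argument gives
$\beta(G)\leq\tau(G)\leq|G|$.
Derksen proved in~\cite{Derksen} that $\beta^1_G(V)\leq 2\tau_G(V)$, and
conjectured that $\beta^i_G(V)\leq(i+1)\tau_G(V)$. After work of
Snowden~\cite{Snowden}, Chardin and Symonds found counterexamples and proved
the corrected inequality
\begin{equation}\label{eqCS}
\beta^i_G(V)\leq (i+1)\tau_G(V)+i-1
\end{equation}
(see~\cite[Theorem 1.2]{CS}). So a good bound for $\tau(G)$ controls the
generators and all the syzygies at once.

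Schmid~\cite{Schmid} showed that
\begin{equation}\label{eqSchmid}
\beta(H)\leq\beta(G)\leq[G:H]\,\beta(H),\qquad
\beta(G)\leq\beta(N)\beta(G/N)
\end{equation}
for subgroups $H$ and normal subgroups $N$. She also observed that for an
abelian group $A$ the number $\beta(A)$ is the Davenport constant $\Dav(A)$.
This is the least $d$ such that every sequence of $d$ elements of $A$ has a
nonempty subsequence with sum zero. By a theorem of van Emde Boas and
Kruyswijk (see~\cite[Theorem 1.1]{AGP}),
\begin{equation}\label{eqDav}
\Dav(A)\leq E\,(1+\log|A|)\qquad\text{if $A$ has exponent $E$}.
\end{equation}
When $E$ is small, this is exponentially better than Noether's bound.

The published improvements for general groups are much weaker. Domokos and
Heged\H us~\cite{DH} and Cziszter and Domokos~\cite{CD} gain constant factors.
Heged\H us, Mar\'oti and Pyber~\cite{HMP} gain a small power of the index of a
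largest characteristic cyclic subgroup. For solvable groups one can apply
(\ref{eqSchmid}) and (\ref{eqDav}) along the derived series. In general,
however, (\ref{eqSchmid}) loses at least a constant factor for each nonabelian
composition factor. Already for the direct powers of $A_5$ it gives only a
power of $|G|$.

In this paper we prove an analogue of (\ref{eqDav}) for all finite groups.
\begin{theorem}\label{theo1}
Let $G$ be a nontrivial finite group, and let $m$ be the largest order of an
element of $G$. Then
$$
\tau(G)\leq B:=(m\log|G|)^{C(\log m)^{16}}.
$$
In particular, for every representation $V$ and every $i\geq 1$ we have
$$
\beta_G(V)\leq B,\qquad \beta^i_G(V)\leq(i+1)B+i-1.
$$
\end{theorem}
These degrees do not change under field extension, so the theorem holds over
every field of characteristic $0$. We have not tried to optimize the number
$16$.

Let $a(G)$ be the maximum of $\beta(A)$ over the abelian subgroups $A$ of $G$.
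This obvious lower bound for $\beta(G)$ turns out to determine $\beta(G)$ up to
quasi-polynomial equivalence.
\begin{corollary}\label{cor2}
For every nontrivial finite group $G$ we have
$$
(m\log|G|)^{1/4}\leq a(G)\leq\beta(G)\leq a(G)^{C(\log m)^{16}}
\leq 2^{C(\log a(G))^{17}}.
$$
\end{corollary}
For groups of bounded exponent, $\beta(G)$ therefore lies between two fixed
powers of $\log|G|$ once $|G|$ is large.

The main step towards Theorem~\ref{theo1} is the case of a direct product of
many small groups.
\begin{theorem}\label{theo3}
Let $n$, $\sigma$ and $E$ be positive integers. Suppose that
$G_1,\dots,G_n$ are groups of order at most $2^\sigma$ whose exponents divide
$E$. Then
$$
\tau(G_1\times\cdots\times G_n)\leq(2En)^{C\sigma^5}.
$$
\end{theorem}
The proof of Theorem~\ref{theo3} is analytic. In Section~\ref{sec3} we replace
$\tau(G)$ by a quantity $L(G)$ which measures how small certain averages over
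$G$ can be. In Section~\ref{sec4} we show that, after a suitable modification,
such an average is dominated by the contribution of one subgroup. In
Section~\ref{sec5} we use this to halve the orders of the large factors $G_i$
simultaneously, at a cost polynomial in $n$. Theorem~\ref{theo1} is deduced in
Section~\ref{sec6}, which is the only place where the classification of finite
simple groups is used.

Our method does not apply in positive characteristic. Also, the exponent in
Theorem~\ref{theo1} grows with $m$, so the theorem does not improve Noether's
bound when $m$ is large, for example when $G$ is simple. The questions at the
end of~\cite{HMP} propose polynomial bounds for $\beta(G)$ in terms of special
subgroups. The following statement is of that kind. We prove it only with an
exponent depending on $m$.
\begin{conjecture}
We have $\tau(G)\leq a(G)^C$ for every finite group $G$.
\end{conjecture}

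\section{Examples}
\begin{example}
A cyclic group of order $m$ acting faithfully on a line has its first
nonconstant invariant in degree $m$. Next, let $G\cong(\ZZ/2)^n$ act on
$\CC[y_0,\dots,y_n]$ by changing an even number of signs. The invariant ring is
minimally generated by $y_0^2,\dots,y_n^2$ and $y_0y_1\cdots y_n$. There is
one relation, and it has degree $2n+2=2\log|G|+2$. So neither $m$ nor
$\log|G|$ can be omitted from Theorem~\ref{theo1}.
\end{example}
\begin{example}
Let $G=A_5^n$. Noether's bound is $60^n$. The subgroup $A_4^n$ is an extension
of $(\ZZ/3)^n$ by $(\ZZ/2)^{2n}$, and $\Dav((\ZZ/p)^r)=r(p-1)+1$
by~\cite{Olson}. Using also the subgroup $(\ZZ/5)^n$, we get from
(\ref{eqSchmid}) that
$$
4n+1\leq\beta(A_5^n)\leq 5^n(2n+1)^2.
$$
Theorem~\ref{theo3} gives $\beta(A_5^n)\leq(2n)^C$. For instance, $G$ acts
on $(\CC^3)^{\otimes n}$ by rotations of the icosahedron in each tensor factor.
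Although this space has dimension $3^n$, its invariants and their relations are
generated in degree polynomial in $n$.
\end{example}

\section{Positive polynomials}\label{sec3}
We view $\CC G$ and its tensor powers as algebras of operators on their regular
representations, so that $g^*=g^{-1}$. An inequality $a\leq b$ between
self-adjoint elements means that $b-a$ is positive semidefinite. We write
$|x|^2=x^*x$. The symbol $\EE$ denotes an average, and $\EE_g$ is the average
over $g\in G$. For a subgroup $H$, the element $e_H=\EE_{h\in H}\,h$ is an
orthogonal projection.

For $x\in\CC G$ and $I\subseteq\{1,\dots,d\}$, let
$x_I\in(\CC G)^{\otimes d}$ be the tensor product with $x$ in the positions of
$I$ and $1$ elsewhere. Then
\begin{equation}\label{eqexpand}
(a+x)^{\otimes d}=\sum_I a_{I^c}\,x_I .
\end{equation}
The elements $P_I=P^G_I=\EE_g\,g_I$ are orthogonal projections. If $I$ and $J$
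are disjoint, then $P_I$ and $P_J$ commute and $P_IP_J\leq P_{I\cup J}$.

\begin{lemma}\label{lemharm}
If $\tau_G(V)>d$, then there is a nonzero $v\in V^{\otimes d}$ with $P_Iv=0$
for all nonempty $I$.
\end{lemma}
\begin{proof}
Choose a nonzero linear form on $\CC[V]_d$ which vanishes on the degree $d$
part of $R_+\CC[V]$. Its composition with the multiplication map
$(V^*)^{\otimes d}\to\CC[V]_d$ is a nonzero tensor $v$. For nonempty $I$,
multiplication sends the image of $P_I$ into $R_+\CC[V]$. Hence $P_Iv=0$.
\end{proof}

A {\it positive polynomial} on $G$ is a function $F:\CC G\to\CC$ given by a
finite sum
$$
F(x)=\sum_{d\geq0}\omega_d(x^{\otimes d}),
$$
where $\omega_d$ is a positive linear functional on $(\CC G)^{\otimes d}$.

\begin{lemma}\label{lempos}
Let $F$ be a positive polynomial, let $a\geq0$ be in $\CC G$ and let
$0\leq t\leq1$.
\begin{enumerate}
\item[(i)] If $a\leq b$, then $0\leq F(a)\leq F(b)$ and
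$0\leq\EE_gF(a+tg)\leq\EE_gF(b+tg)$.
\item[(ii)] The function $x\mapsto\EE_gF(tg+(1-t)x)$ is a positive polynomial
on $G$. If $M$ is normal in a subgroup $H$, then
$x\mapsto F(a+\frac12e_Mx)$ is a positive polynomial on $H/M$.
\item[(iii)] For all $x,y\in\CC G$ and every orthogonal projection
$e\in\CC G$,
\begin{align*}
|F(a+x^*y)|^2&\leq F(a+x^*x)\,F(a+y^*y),\\
|\EE_gF(a+teg)|^2&\leq F(a+te)\;\EE_gF(a+tg).
\end{align*}
\item[(iv)] If $q\leq p$ are orthogonal projections in $\CC G$ and
$0<\delta\leq\frac12$, then
$$
F\Big(\frac{1+p}2-\delta(p-q)\Big)\leq
F\Big(\frac{1+p}2\Big)^{1-\delta}F\Big(\frac{1+q}2\Big)^{\delta}.
$$
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (i) and (ii) follow from (\ref{eqexpand}), because tensor products of
positive elements are positive. For the second half of (ii), note that
$hM\mapsto e_Mh$ defines a (nonunital) $*$-homomorphism $\CC[H/M]\to\CC G$.

The Cauchy--Schwarz inequality for $\omega_d$ gives
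\begin{align*}
|\omega_d(a_{I^c}x_I^*y_I)|^2&\leq
\omega_d(a_{I^c}x_I^*x_I)\,\omega_d(a_{I^c}y_I^*y_I),\\
|\omega_d(a_{I^c}e_IP_I)|^2&\leq
\omega_d(a_{I^c}e_I)\,\omega_d(a_{I^c}P_I).
\end{align*}
We obtain (iii) by summing over $d$ and $I$ and using Cauchy--Schwarz again.

For (iv), the function $F(x_1q+x_2(p-q)+x_3(1-p))$ is a polynomial in the
scalars $x_1,x_2,x_3$ with nonnegative coefficients. Put $x_1=1$ and
$x_3=\frac12$, and call the resulting polynomial $\phi(x_2)$. By H\"older's
inequality,
$\phi(1-\delta)\leq\phi(2^{-\delta})\leq\phi(1)^{1-\delta}\phi(\frac12)^\delta$.
\end{proof}

Define $L(G)$ as the least integer $L\geq1$ with the following property. For
every positive polynomial $F$ on $G$ there is a $t\in[\frac14,\frac12]$ such
that
$$
\EE_gF(1-t+tg)\geq2^{-L}F(1).
$$
If there is no such integer, we put $L(G)=\infty$. For the trivial group,
$L(G)=1$. Recall that a {\it section} of $G$ is a quotient of a subgroup.

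\begin{lemma}\label{lemtauL}
We have $\tau(G)\leq3L(G)$. If $H$ is a section of $G$, then $L(H)\leq L(G)$.
\end{lemma}
\begin{proof}
Suppose that $\tau_G(V)>d=3L(G)$. Give $V$ an invariant Hermitian inner
product, take a unit vector $v$ as in Lemma~\ref{lemharm}, and let
$F(x)=\langle x^{\otimes d}v,v\rangle$. For $t\in[\frac14,\frac12]$ we get
$$
\EE_gF(1-t+tg)=(1-t)^d\leq(27/64)^{L(G)}<2^{-L(G)}F(1),
$$
a contradiction.

A positive polynomial on a quotient pulls back to one on $G$. A positive
polynomial on a subgroup $H$ extends to $G$, since a positive definite function
on $H^d$ remains positive definite when it is extended by zero to $G^d$. For
this extension, $P^G_I\leq P^H_I$ implies
$\EE_gF(1-t+tg)\leq\EE_{h\in H}F(1-t+th)$. The second statement follows.
\end{proof}

The interval in the definition of $L(G)$ is not important.
\begin{lemma}\label{lemboost}
Let $r$ be a positive integer. Suppose that for every positive polynomial $F$
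on $G$ there is a $t\in[\frac1{32},\frac14]$ with
$\EE_gF(1-t+tg)\geq2^{-r}F(1)$. Then $L(G)\leq11r$.
\end{lemma}
\begin{proof}
Fix $F$ and put $\phi(u)=\EE_gF(1-u+ug)$. Given $0\leq u<\frac14$, apply the
hypothesis to $x\mapsto\EE_gF(ug+(1-u)x)$. With $u'=u+(1-t')$, where
$1-t'=(1-u)t$, we obtain
$$
2^{-r}\phi(u)\leq\EE_{g}\EE_{g'}F\big(1-u'+ug+(u'-u)g'\big)\leq\phi(u').
$$
The last inequality follows by expanding and using $P_IP_J\leq P_{I\cup J}$.
We have $\frac3{128}\leq u'-u\leq\frac14$. Starting from $u=0$, we therefore
reach $[\frac14,\frac12]$ in at most $11$ steps.
\end{proof}

\begin{lemma}\label{lemab}
If $A$ is an abelian normal subgroup of $G$, then
$$
L(G)\leq726\,\Dav(A)\,L(G/A).
$$
\end{lemma}
\begin{proof}
Write $\Dav=\Dav(A)$. We first recall a counting result which goes back to
Olson~\cite{Olson}. In a sequence of $d$ elements of $A$, every value which is
the sum of a subsequence is the sum of at least $2^{d-\Dav+1}$ subsequences.
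This is clear for $d<\Dav$. Otherwise, suppose that the index set $I$ gives the
value. Negate the terms in $I$ and choose a nonempty index set $Z$ with sum
zero in the new sequence. The symmetric difference of $I$ and $Z$ gives the
same value as $I$. For $i\in Z$ the value is thus attained both with and
without the $i$-th term, and we apply induction twice to the other $d-1$ terms.

We apply this to the character group of $A$. Diagonalizing the action of $A$
then gives
\begin{equation}\label{eqolson}
\EE_{h\in A}\Big(\frac{1+h}2\Big)^{\otimes d}\geq2^{-\Dav}
\qquad\text{for all }d.
\end{equation}

Let $\lambda=L(G/A)$, which we may assume to be finite, and let
$n=64\lambda$. For a positive polynomial $F$ on $G$, define a function on
$(G/A)^n$ by
$$
\psi(g_1,\dots,g_n)=\EE_{h_1,\dots,h_n\in A}\,
F\Big(\frac12+\frac1{2n}\sum_{j=1}^n\frac{1+g_jh_j}2\Big).
$$
Expanding and using (\ref{eqolson}) for each $j$, we find that
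$\psi(1)\geq2^{-n\Dav}F(1)$. Moreover, $\psi$ is a nonnegative linear
combination of the functions
\begin{equation}\label{eqterm}
\omega_d\Big(\prod_{j=1}^n(g_j)_{I_j}P^A_{I_j}\Big),
\end{equation}
with $I_1,\dots,I_n$ disjoint. So $\psi$ extends to a positive functional on
$\CC[G/A]^{\otimes n}$.

Apply the definition of $\lambda$ to $x\mapsto\psi(x^{\otimes n})$. For some
$t\in[\frac14,\frac12]$, the expected value of $\psi(P^{G/A}_J)$ is at least
$2^{-\lambda}\psi(1)$, where $J\subseteq\{1,\dots,n\}$ contains each index
independently with probability $t$. By Hoeffding's inequality, $|J|<n/8$ has
probability at most $\exp(-n/32)\leq2^{-\lambda-1}$. Since
$\psi(P^{G/A}_J)\leq\psi(1)$ for all $J$, there is a $J$ with $|J|\geq n/8$ and
$\psi(P^{G/A}_J)\geq2^{-\lambda-1}\psi(1)$.

The value of (\ref{eqterm}) at $P_J^{G/A}$ is
$\omega_d(P^G_I\prod_jP^A_{I_j})$, where $I=\bigcup_{j\in J}I_j$. These
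projections commute because $A$ is normal, so the value is at most
$\omega_d(P^G_I)$. Adding up, and putting
$u=|J|/(4n)\in[\frac1{32},\frac14]$, we get
$$
\EE_gF(1-u+ug)\geq\psi(P^{G/A}_J)\geq2^{-\lambda-1-n\Dav}F(1)
\geq2^{-66\Dav\lambda}F(1).
$$
Now use Lemma~\ref{lemboost}.
\end{proof}

\section{A general reduction to sections}\label{sec4}
Let $\diam(H)$ be the least integer $\Delta\geq1$ such that, for every
generating set $X$ of $H$, each element of $H$ is a product of at most $\Delta$
elements of $X\cup X^{-1}$. For a vector $v$ in a unitary representation we have
$$
\|v-e_Hv\|\leq\max_{h\in H}\|v-hv\|\leq\Delta\max_{x\in X}\|v-xv\|.
$$
This gives the standard estimate
\begin{equation}\label{eqgap}
1-e_H\leq\diam(H)^2\sum_{x\in X}|1-x|^2.
\end{equation}

In the next proposition we choose a subgroup $M$ which acts almost trivially
from the point of view of $F$. Condition (a) makes sure that no other
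conjugate $M^g=g^{-1}Mg$ competes with $M$. Only elements of the normalizer
$N_G(M)$ then contribute to our average, and we can divide by $M$. The choice
of $M$ by a weighted maximum is in the spirit of the Harder--Narasimhan
filtration.

\begin{proposition}\label{propred}
Let $\cS$ be a set of subgroups of $G$ containing the trivial subgroup, with a
weight function $\gamma:\cS\to\{0,1,\dots,\Gamma\}$. Let
$k,\ell,\Delta,\lambda$ be positive integers such that $|G|\leq2^\ell$ and
$\diam(H)\leq\Delta$ for all subgroups $H$. Assume the following.
\begin{enumerate}
\item[(a)] If $M\in\cS$ and $M^g\neq M$, then there are $M_-,M_+\in\cS$ with
$M_-\subseteq M\cap M^g$ and $M_-\subseteq M_+\subseteq(MM^g)^k$, such that
$$
\gamma(M_+)-\gamma(M_-)\geq128k^2\big(\gamma(M)-\gamma(M_-)\big)>0.
$$
\item[(b)] If $M\in\cS$ is normal in a subgroup $H$, and $H$ contains no member
of $\cS$ of larger weight than $M$, then $L(H/M)\leq\lambda$.
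\end{enumerate}
Then $L(G)\leq1200\,(\Gamma+1)\Delta^2\ell^3\lambda$.
\end{proposition}
\begin{proof}
We verify the hypothesis of Lemma~\ref{lemboost}. Let $F$ be a positive
polynomial. We may assume that $F(1)=1$. Put
$$
\Lambda=2(\lambda+\ell+1),\qquad W=17\ell^2\Delta^2\Lambda,\qquad
f(H)=F\Big(\frac{1+e_H}2\Big).
$$
The function $f$ is decreasing in the subgroup $H$, and equals $1$ on the
trivial subgroup. Choose $M\in\cS$ such that $2^{W\gamma(M)}f(M)$ is maximal.
Then
\begin{equation}\label{eqmax}
f(M)\geq2^{-W\Gamma},\qquad
f(M')\leq2^{W(\gamma(M)-\gamma(M'))}f(M)\quad\text{for }M'\in\cS.
\end{equation}

Let $e=e_M$. Consider sequences $g_1,\dots,g_n$ in $N_G(M)$ with
$g_i\notin\langle M,g_1,\dots,g_{i-1}\rangle$ for all $i$. Such a sequence has
length at most $\ell$, and its members commute with $e$. Hence
$$
b=\frac1{16\ell}\sum_{i=1}^ne\,|1-g_i|^2
$$
satisfies $0\leq b\leq\frac14$. Choose a longest such sequence for which
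\begin{equation}\label{eqPhi}
\Phi:=F\Big(\frac{1+e}2-b\Big)\geq2^{-n\Lambda}f(M).
\end{equation}
This is possible because the empty sequence satisfies (\ref{eqPhi}). Let
$H=\langle M,g_1,\dots,g_n\rangle$ and $a=\frac12-b$. Then $0\leq a\leq\frac12$
and $\Phi=F(a+\frac12e)>0$.

\smallskip
{\it Step 1: the contribution of $H$.}
Apply (\ref{eqgap}) to $\langle g_1,\dots,g_n\rangle$ and multiply by $e$. This
gives $b\geq\delta(e-e_H)$ with $\delta=1/(16\ell\Delta^2)$. By
Lemma~\ref{lempos}(i) and (iv), $\Phi\leq f(M)^{1-\delta}f(H)^\delta$. Together
with (\ref{eqPhi}) this yields
$$
f(H)\geq2^{-n\Lambda/\delta}f(M)>2^{-W}f(M).
$$
By (\ref{eqmax}), $H$ contains no member of $\cS$ of larger weight than $M$. So
$L(H/M)\leq\lambda$ by (b). We apply this to $x\mapsto F(a+\frac12ex)$ and
obtain a $t\in[\frac14,\frac12]$ such that
\begin{equation}\label{eqmain}
\EE_{h\in H}F(a+\tfrac12y_h)\geq2^{-\lambda}\Phi,
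\qquad\text{where }y_g=e(1-t+tg).
\end{equation}

\smallskip
{\it Step 2: the other elements.} We claim that
\begin{equation}\label{eqclaim}
F(a+\tfrac12|y_g|^2)\leq2^{-\Lambda}\Phi\qquad\text{for all }g\notin H.
\end{equation}
Let $e'=g^{-1}eg=e_{M^g}$. Multiplying out shows that
\begin{equation}\label{eqy}
|y_g|^2=(1-t)e+te'-t(1-t)\,(1-g)^*e(1-g).
\end{equation}

Suppose first that $g\in N_G(M)$. Then $e'=e$, and $t(1-t)\geq\frac3{16}$ gives
$$
a+\tfrac12|y_g|^2\leq\frac{1+e}2-b-\frac1{16\ell}\,e\,|1-g|^2.
$$
The longer sequence $g_1,\dots,g_n,g$ violates (\ref{eqPhi}). So the value of
$F$ at the right hand side is less than
$2^{-(n+1)\Lambda}f(M)\leq2^{-\Lambda}\Phi$.

Suppose now that $g\notin N_G(M)$. Take $M_-$ and $M_+$ as in (a), and let
$p=e_{M_-}$ and $q=e_{M_+}$. Then $p\geq e$, $p\geq e'$ and $p\geq q$. For a
vector $v$ and $x\in M$ we have $\|v-xv\|\leq2\|v-ev\|$, and similarly for
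$M^g$. From $M_+\subseteq(MM^g)^k$ we get
$$
\|v-qv\|\leq2k\big(\|v-ev\|+\|v-e'v\|\big).
$$
We square this and apply it to the vectors in the image of $p$. The result is
$$
p-q\leq8k^2\big((p-e)+(p-e')\big).
$$
Both $t$ and $1-t$ are at least $\frac14$, so (\ref{eqy}) implies
$|y_g|^2\leq p-(p-q)/(32k^2)$. With $\eta=1/(64k^2)$, Lemma~\ref{lempos}(i)
and (iv) and (\ref{eqmax}) give
\begin{align*}
F(a+\tfrac12|y_g|^2)&\leq f(M_-)^{1-\eta}f(M_+)^{\eta}\\
&\leq2^{W(\gamma(M)-\gamma(M_-))-W\eta(\gamma(M_+)-\gamma(M_-))}f(M).
\end{align*}
By (a) the exponent is at most $-W$. Since $W\geq(n+1)\Lambda$, the claim
(\ref{eqclaim}) follows from (\ref{eqPhi}).

\smallskip
{\it Step 3: the average over $G$.} We have $y_g=ey_g$. For $g\notin H$, the
first inequality of Lemma~\ref{lempos}(iii) and (\ref{eqclaim}) show that
$$
|F(a+\tfrac12y_g)|\leq2^{-\Lambda/2}\Phi=2^{-\lambda-\ell-1}\Phi.
$$
There are at most $2^\ell$ such terms. By (\ref{eqmain}), the terms with
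$g\in H$ add up to at least $2^{-\lambda}\Phi$. Therefore
$$
|\EE_gF(a+\tfrac12y_g)|\geq2^{-\ell}\,2^{-\lambda-1}\Phi=2^{-\Lambda/2}\Phi.
$$
Let $u=t/2\in[\frac18,\frac14]$ and $a'=a+(\frac12-u)e$. Then
$a+\frac12y_g=a'+ueg$, and we have $F(a'+ue)=\Phi$ and $0\leq a'\leq1-u$. The
second inequality of Lemma~\ref{lempos}(iii) gives
$$
2^{-\Lambda}\Phi^2\leq\Phi\;\EE_gF(a'+ug)\leq\Phi\;\EE_gF(1-u+ug).
$$
Using (\ref{eqPhi}) and (\ref{eqmax}) once more, we conclude that
$$
\EE_gF(1-u+ug)\geq2^{-(n+1)\Lambda}f(M)\geq2^{-W(\Gamma+1)}.
$$
Lemma~\ref{lemboost} gives $L(G)\leq11W(\Gamma+1)$. This implies the stated
bound, because $\Lambda\leq6\ell\lambda$.
\end{proof}

\section{Bounds for direct products}\label{sec5}
Let $\prod_\alpha S_\alpha$ be a direct product of nonabelian simple groups. A
{\it strip} is a nontrivial subgroup which projects isomorphically onto some of
the $S_\alpha$ and trivially to the others. We say that it {\it involves} the
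former. Scott's lemma~\cite[p.~328]{Scott} says that a subgroup whose
projection to each $S_\alpha$ is trivial or surjective is a direct product of
strips, no two of which involve the same factor.

We need a bound for diameters. The arguments in the next proof are those of
Babai and Seress~\cite[Section 5]{BS}.
\begin{lemma}\label{lemdiam}
Let $s=2^\sigma$.
\begin{enumerate}
\item[(i)] A direct product of $r\geq1$ nonabelian simple groups of order at
most $s$ has diameter at most $8r^3s^3$.
\item[(ii)] With $G_1,\dots,G_n$ as in Theorem~\ref{theo3}, every subgroup $H$
of $G_1\times\cdots\times G_n$ satisfies $\diam(H)\leq(2En)^{C\sigma^2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We may assume that $r\geq2$. Fix a generating set and a simple factor $S$.
For each other factor $S'$ there is a word of length at most $s^2$ which is
nontrivial in $S$ and trivial in $S'$, because $|S\times S'|\leq s^2$. Suppose
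that two words of length at most $l$ are nontrivial in $S$. After conjugating
one of them by a word of length at most $s$, their commutator is nontrivial in
$S$. It has length at most $4l+4s$, and it is trivial wherever one of the two
words is. After $\lceil\log r\rceil$ rounds of pairing we have a nontrivial
element of $S$, and all its conjugates have length at most $8r^2s^2$. Every
element of $S$ is a product of at most $s$ of these conjugates. We do this for
each of the $r$ factors.

(ii) If $N$ is normal in $H$, then the Schreier generators of $N$ have length
at most $2\diam(H/N)+1$. Hence
\begin{equation}\label{eqschreier}
\diam(H)\leq4\diam(N)\diam(H/N).
\end{equation}
We may assume that $H$ projects onto each $G_i$. By repeating terms in a chief
series, we can choose normal series
$G_i=G_{i,0}\supseteq\cdots\supseteq G_{i,2\sigma}=1$ such that
$G_{i,j}/G_{i,j+1}$ is abelian for even $j$, and is trivial or a nonabelian
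chief factor for odd $j$. Let $H_j=H\cap\prod_iG_{i,j}$. For even $j$, the
group $H_j/H_{j+1}$ is abelian. Each of its generating sets contains a
generating set of size at most $\sigma n$, so its diameter is at most
$E\sigma n$. For odd $j$, its image in $G_{i,j}/G_{i,j+1}$ is normalized by
$G_i$, and hence is trivial or everything. By Scott's lemma, $H_j/H_{j+1}$ is
then a product of at most $\sigma n$ nonabelian simple groups of order at most
$s$. Now (ii) follows from (i) and (\ref{eqschreier}).
\end{proof}

Fix $E$. Let $\mathcal L(\sigma,n)$ be the maximum of $L(G)$ over all direct
products $G$ of at most $n$ groups which have order at most $2^\sigma$ and
exponent dividing $E$.

\begin{proposition}\label{prophalf}
Let $G=G_1\times\cdots\times G_n$ be as in Theorem~\ref{theo3}, and let
$s=2^\sigma$. Suppose that every $G_i$ with $|G_i|>s/2$ has a unique minimal
normal subgroup $N_i$, and that $N_i$ is nonabelian. Then
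$$
L(G)\leq(2En)^{C\sigma^3}\mathcal L(\sigma-1,n).
$$
\end{proposition}
\begin{proof}
Let $\pi_i:G\to G_i$ be the projection, and call $i$ {\it large} if
$|G_i|>s/2$. The {\it support} of a subgroup $D$ is the set of $i$ with
$\pi_i(D)\neq1$. We call a nontrivial subgroup $D$ a {\it diagonal} if every
$i$ in its support is large and $\pi_i$ maps $D$ isomorphically onto a normal
subgroup of $N_i$. Then $D\cong S^u$, where $S$ is a nonabelian simple group
and $1\leq u\leq\sigma$. If $D$ has support $c$, we define its height as
$$
h(D)=u+\sigma\big(\lfloor\log n\rfloor-\lfloor\log|c|\rfloor\big).
$$
We have $1\leq h(D)\leq\sigma\log(2n)$. A diagonal whose support has at most
$|c|/2$ elements has larger height than $D$.

Let $\cS$ be the set of all products of diagonals with disjoint supports,
including the empty product. The factors of such a product are determined by
it, since every simple factor of a diagonal $D$ has the same support as $D$.
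Put $k=2^{12\sigma^2}$ and
$$
\gamma(D_1\times\cdots\times D_r)=\sum_{j=1}^r(128k^2)^{h(D_j)}.
$$
The weights are at most $(2n)^{C\sigma^3}$. We will apply
Proposition~\ref{propred} with $\ell=\sigma n$, with $\Delta$ given by
Lemma~\ref{lemdiam}(ii), and with $\lambda=\mathcal L(\sigma-1,n)$, which we
may assume to be finite. It remains to verify conditions (a) and (b).

\smallskip
{\it Condition} (a). Let $D\cong S^u$ be a diagonal with support $c$, and
suppose that $D^g\neq D$. The group $D^g$ is again a diagonal with support $c$.
We claim that $U=\langle D,D^g\rangle$ contains a diagonal $D^+$ with
$h(D^+)>h(D)$.

Write $\prod_{i\in c}N_i=\prod_\alpha S_\alpha$ with $S_\alpha\cong S$. For
$i\in c$, the group $\pi_i(U)$ is normal in $N_i$, so it is a product of some
of the $S_\alpha$. By Scott's lemma, $U=U_1\times\cdots\times U_r$ is a product
of strips involving disjoint sets of factors. Each $\pi_i(U_j)$ is trivial or
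is a simple normal subgroup of $\pi_i(U)$, and in the second case it is one of
the $S_\alpha$. So every $U_j$ is a diagonal.

Let $X$ be a simple factor of $D$ or of $D^g$. It is a strip which involves
exactly one factor of $N_i$ for each $i\in c$. Consider those $U_j$ to which
$X$ projects nontrivially. The factors involved in $X$ are exactly those
involved in one of these $U_j$. So the supports of these $U_j$ form a partition
of $c$. If for some $X$ this partition has at least two parts, then some $U_j$
has a support of size at most $|c|/2$, and we take $D^+=U_j$. Otherwise every
$U_j$ has support $c$, because the groups $X$ generate $U$. The kernel of
$\pi_i$ on $U$ is a product of some of the $U_j$, so it is then trivial for all
$i\in c$. Hence $U$ is a diagonal with support $c$ which properly contains $D$,
and we take $D^+=U$. This proves the claim.

The group $U$ can be generated by $2\sigma$ elements, so it has at most
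$s^{2\sigma}$ homomorphisms to $S$. Thus $r\leq s^{2\sigma}$, and
Lemma~\ref{lemdiam}(i) gives $\diam(U)\leq k$. In particular,
$D^+\subseteq(DD^g)^k$.

Now let $M\in\cS$ with $M^g\neq M$. Let $M_-$ be the product of those diagonal
factors of $M$ which are normalized by $g$. Let $M_+$ be the product of $M_-$
and the groups $D^+$, where $D$ runs over the remaining factors. Subgroups with
disjoint supports commute, so $M_+\subseteq(MM^g)^k$. The inequality for the
weights follows from $h(D^+)\geq h(D)+1$.

\smallskip
{\it Condition} (b). Let $M$ and $H$ be as in (b). Call $i$ {\it full} if
$|\pi_i(H)|>s/2$. In that case $i$ is large and $\pi_i(H)=G_i$. Let $K_j$ be
the kernel of $\pi_j$ on $H$. We divide the full indices into classes according
to their kernels. Fix a class $c$ and an index $i\in c$.

If $X$ is normal in $H$ and $\pi_i(X)\neq1$, then $\pi_i(X)\supseteq N_i$. If
$X$ and $Y$ are two such subgroups, then
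\begin{equation}\label{eqmeet}
\pi_i(X\cap Y)\supseteq[\pi_i(X),\pi_i(Y)]\supseteq[N_i,N_i]=N_i.
\end{equation}
If $K_j\subseteq K_i$, then $|\pi_i(H)|$ divides $|\pi_j(H)|\leq s$, which
forces $K_j=K_i$ and $j\in c$. So $\pi_i(K_j)\neq1$ for all $j\notin c$. By
(\ref{eqmeet}), the normal subgroup
$$
B_c=\{x\in H\mid\pi_i(x)\in N_i\text{ and }\pi_j(x)=1\text{ for all }j\notin c\}
$$
projects onto $N_i$. The indices in $c$ have the same kernel, and for $j\in c$
the isomorphism $G_i\cong H/K_i\cong G_j$ takes $N_i$ to $N_j$. It follows that
$\pi_j$ maps $B_c$ isomorphically onto $N_j$ for every $j\in c$. Thus $B_c$ is
a diagonal with support $c$.

If $\pi_i(M)=1$, then the support of $M$ is disjoint from $c$. In that case
$M\times B_c$ is a member of $\cS$ which lies in $H$ and has larger weight than
$M$, contrary to the assumption. So $\pi_i(M)\neq1$. Now (\ref{eqmeet}) shows
that $M\cap B_c$ projects onto $N_i$, which means that $B_c\subseteq M$.

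Consider the homomorphism
$$
H\longrightarrow\prod_{j\text{ full}}G_j/N_j\times
\prod_{j\text{ not full}}\pi_j(H).
$$
An element of its kernel agrees on each class $c$ with an element of $B_c$, and
is trivial at the indices which are not full. So the kernel is
$\prod_cB_c$, which lies in $M$. Hence $H/M$ is a section of the group on the
right, all of whose $n$ factors have order at most $s/2$. By
Lemma~\ref{lemtauL}, $L(H/M)\leq\mathcal L(\sigma-1,n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo3}]
Consider a factor $G_i$ of order greater than $2^{\sigma-1}$. If it has two
distinct minimal normal subgroups $N$ and $N'$, we embed it in
$G_i/N\times G_i/N'$ and replace it by these two factors. By
Lemma~\ref{lemtauL} this does not decrease $L$. We now have at most $2n$
factors, and each factor of order greater than $2^{\sigma-1}$ has a unique
minimal normal subgroup. Let $A$ be the product of those of these subgroups
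which are abelian. Then $\Dav(A)\leq E(1+\sigma n)$ by (\ref{eqDav}), and
Proposition~\ref{prophalf} applies to the quotient by $A$. With
Lemma~\ref{lemab} we obtain
$$
\mathcal L(\sigma,n)\leq(2En)^{C\sigma^3}\mathcal L(\sigma-1,2n).
$$
Since $\mathcal L(0,n)=1$ for all $n$, it follows that
$$
\mathcal L(\sigma,n)\leq(2^{\sigma}En)^{C\sigma^4}\leq(2En)^{C\sigma^5}.
$$
The theorem now follows from $\tau(G)\leq3L(G)$.
\end{proof}

\section{Bounds for arbitrary finite groups}\label{sec6}
We begin with the version of Schmid's inequality for $\tau$.
\begin{lemma}\label{lemmult}
If $N$ is normal in $G$, then $\tau(G)\leq\tau(N)\tau(G/N)$.
\end{lemma}
\begin{proof}
Let $r=\tau(G/N)$. Every form of degree $r\tau(N)$ lies in the ideal generated
by the products $f_1\cdots f_r$ with $f_j\in\CC[V]^N_+$. Given such a product,
choose a finite dimensional $G/N$-submodule $Y$ of $\CC[V]^N_+$ which contains
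all the $f_j$. In the symmetric algebra of $Y$, the product lies in the ideal
generated by the $G/N$-invariants of positive degree. These invariants map to
$R_+$, so $f_1\cdots f_r\in R_+\CC[V]$.
\end{proof}

For $p$-groups a crude estimate is enough. As in Olson's work on the abelian
case~\cite{Olson}, we use that the augmentation ideal is nilpotent modulo $p$.
\begin{lemma}\label{lemp}
If $p$ is prime and $G\neq1$ has order $p^n$ and exponent $E$, then
$\tau(G)\leq En^3+1$.
\end{lemma}
\begin{proof}
By the theorems of Jennings~\cite{Jennings} and Lazard
(see~\cite[Chapters 11 and 12]{DDMS}), the augmentation ideal of
$\mathbb F_pG$ has nilpotency index $1+(p-1)\sum_i i\,n_i$. Here
$p^{n_i}=|D_i/D_{i+1}|$, and $D_i$ is generated by the $p^l$-th powers of
elements in the $j$-th term of the lower central series, for all $j,l$ with
$jp^l\geq i$. So $D_i=1$ for $i>nE/p$, and the index is at most $\nu=En^2$.
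Consequently, any product of $\nu$ elements of the form $1-g$ lies in $p\ZZ G$.

Let $d=n\nu+1$ and
$$
X=\EE_g(1-g)^{\otimes d}=\sum_I(-1)^{|I|}P_I.
$$
Then $X^\nu\in p^{d-n\nu}\ZZ[G^d]=p\,\ZZ[G^d]$, so the eigenvalues of $X^\nu/p$
in any representation are algebraic integers. If $\tau_G(V)>d$, then the vector
of Lemma~\ref{lemharm} satisfies $Xv=v$. This gives the eigenvalue $1/p$, a
contradiction.
\end{proof}

The last lemma collects known facts about groups with small element orders.
\begin{lemma}\label{lemseries}
Let $G\neq1$ have largest element order $m$, and put $\mu=\log m$.
\begin{enumerate}
\item[(i)] There is a subnormal series of $G$ in which at most $C\mu^7$ factors
have prime power order, and the other factors, at most $4\mu^3$ in number, are
direct products of nonabelian simple groups.
\item[(ii)] If a section of $G$ is a direct product of nonabelian simple
groups, then each of these has order at most $2^{C\mu^2}$, and the exponent of
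the product is at most $m^{C\mu^3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $H$ be a solvable section of $G$. If a Sylow $p$-subgroup of $H$ has
exponent $p^l$, then the $p$-length of $H$ is at most $2l\leq2\mu$. This is due
to Hall and Higman~\cite{HH} for odd $p$; for $p=2$ see~\cite{Bryukhanova}.
Zhang~\cite{Zhang} proved that if every element order of a solvable group has
at most $r$ distinct prime divisors, then the group order has at most
$r(r+3)/2$. So at most $2\mu^2$ primes divide $|H|$.

The Fitting height of a solvable group is at most the sum of its $p$-lengths.
Indeed, a minimal counterexample has a unique minimal normal subgroup, say a
$p$-group. Its Fitting subgroup is then $O_p=O_{p',p}$, and dividing by it
lowers both the Fitting height and the $p$-length by one. This contradicts
minimality. Hence $H$ has Fitting height at most $4\mu^3$. A nilpotent section
of $G$ has at most $\mu$ nontrivial Sylow subgroups. So $H$ has a normal series
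with at most $4\mu^4$ factors, all of prime power order.

Khukhro and Shumyatsky~\cite{KS} proved that $G$ has a normal series whose
factors are solvable or are direct products of nonabelian simple groups, and in
which the number of nonsolvable factors is at most the largest Fitting height
of a solvable subgroup. Merging adjacent solvable factors and then refining
them gives (i).

(ii) By the classification, a nonabelian simple group $S$ with element orders
at most $m$ satisfies $\log|S|\leq C\mu^2$. For $S=A_n$ this follows from
Landau's estimate $\mu\geq\sqrt{n\log n}/C$. If $S$ is of Lie type, of
untwisted rank $r$ over $\mathbb F_q$, then $|S|\leq q^{Cr^2}$ and
$m\geq q^{r/C}$. For the last inequality one can use a Singer cycle in a
section $\mathrm{PSL}_{r'}(q)$ with $r'\geq\max(2,r/4)$, or an element of order
$q-1$ in the case of a Suzuki group. The finitely many remaining groups only
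affect $C$.

Now choose a minimal set of simple factors whose orders together contain all
primes dividing the order of the product. Each chosen factor has a prime
divisor which the others do not have, and the product of these primes is an
element order. So at most $\mu$ factors are chosen, and there are at most
$C\mu^3$ primes. Each prime contributes a factor of at most $m$ to the
exponent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo1}]
Put $x=m\log|G|\geq2$, and take the series of Lemma~\ref{lemseries}(i). A
factor $Q$ of prime power order satisfies $\tau(Q)\leq x^4$ by
Lemma~\ref{lemp}. Any other factor $Q$ is a product of at most $\log|G|$ simple
groups. By Lemma~\ref{lemseries}(ii) we can apply Theorem~\ref{theo3} to it
with $\sigma\leq C\mu^2$ and $2En\leq x^{C\mu^3}$. This gives
$\tau(Q)\leq x^{C\mu^{13}}$. By Lemma~\ref{lemmult},
$$
\tau(G)\leq(x^4)^{C\mu^7}\,(x^{C\mu^{13}})^{4\mu^3}\leq x^{C\mu^{16}}.
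$$
The bounds for generators and syzygies follow from
$\beta_G(V)\leq\tau_G(V)$ and (\ref{eqCS}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
Write $a=a(G)$. By (\ref{eqSchmid}) we have $m\leq a\leq\beta(G)$. If
$A\cong\prod_i\ZZ/n_i$ is a subgroup of $G$, then
$$
1+\log|A|\leq1+\sum_i(n_i-1)\leq\Dav(A)\leq a.
$$
Let $P$ be a Sylow subgroup of $G$, and let $A$ be a maximal abelian normal
subgroup of $P$. Then $A$ is its own centralizer in $P$, so
$$
|P|\leq|A|\,|\operatorname{Aut}(A)|\leq|A|^{1+\log|A|}\leq2^{a^2}.
$$
At most $m\leq a$ primes divide $|G|$. Hence $\log|G|\leq a^3$ and
$m\log|G|\leq a^4$. The remaining inequalities follow from
Theorem~\ref{theo1}.
\end{proof}

\end{document}
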